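# Monotone single index models: rank statistics and the $n^{4/9}$ rate of profile estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rate of convergence of two classical estimators of the index in the monotone single index model: the least squares estimator and, for binary responses, Cosslett's maximum likelihood estimator. They were known to converge at least at rate $n^{1/3}$, and their $\sqrt n$-consistency was an open question. We answer it in the negative. For regular models in any dimension $d\ge 2$, the error is of order $n^{-4/9}$, from above and from below, up to logarithmic factors. In addition, the profile likelihood ratio statistic at the true index diverges like $n^{1/9}$. Our approach has a parallel in a principle from sensitivity analysis, due to Gamboa, Gremaud, Klein and Lagnoux: neighbors in rank behave like Pick-Freeze replicates.

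## 1. Introduction

Single index models describe a response $Y$ through one linear combination of the covariates:
$$\mathbb E[Y\mid X]=\psi_0(\alpha_0^\top X),\qquad X\in\mathbb R^d,\quad \|\alpha_0\|=1. \tag{1}$$
The link $\psi_0$ is often unknown but nondecreasing, as in binary choice models and in linear regression with current status data. One may then estimate $(\alpha_0,\psi_0)$ by least squares or maximum likelihood over all directions and all nondecreasing links, with no tuning parameter.

Cosslett [7] introduced this estimator for binary choice in 1983 and proved its consistency. Murphy, van der Vaart and Wellner [18] obtained the rate $n^{1/3}$ in current status regression, and Balabdaoui, Durot and Jankowski [1] obtained it for least squares. These results are only upper bounds, inherited from the estimation of the link. Other procedures reach the rate $\sqrt n$, by smoothing [14, 16], by solving a score equation [3, 10], or by imposing convexity [17]. Whether the original estimators do so is left open in [2, 3, 10]. To our knowledge, no exponent larger than $1/3$ has been proved and $1/2$ has not been excluded.

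In a different context, Gamboa, Gremaud, Klein and Lagnoux [9], building on Chatterjee [5], estimate $\mathbb E[\mathbb E[Y\mid V]^2]$ from a single sample. The Pick-Freeze method would require a second response at each value of $V$. They use instead the response of the next observation in rank.

In this paper, we study a similar effect in the profile criterion of model (1). A slight tilt of the direction replaces each response, in the ranked sample, by one of its neighbors. The criterion at the new direction is therefore a replicate of the old one, with almost the same mean and partly fresh noise. We measure this noise and find that it outweighs the usual linear term. It leads to the exponent $4/9$, strictly between the known bound and the parametric rate.

Section 2 defines the estimators and states our assumptions. Section 3 recalls the rank-based method and writes the criterion as a rank statistic. Section 4 contains the main theorem, an outline of its proof and a comparison with other procedures. Section 5 concludes, and the proofs are given in Appendices A and B.

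We recall that the unpublished report [22], which we have not been able to consult again, suggests an exponent near $0.45$ on numerical grounds.

## 2. Single index models and profile estimation

**Context and assumptions.** We observe i.i.d. copies $(X_i,Y_i)_{i\le n}$ of $(X,Y)$ satisfying (1), with $d\ge2$ fixed. We assume the following.

- **(A1)** $X$ has a density $p$ supported on a compact convex set $\mathcal X$ with nonempty interior. The restriction of $p$ to $\mathcal X$ is positive and Lipschitz.
- **(A2)** On the interval $I=\{\alpha_0^\top x: x\in\mathcal X\}$, the link $\psi_0$ is twice continuously differentiable and $\psi_0'>0$.
- **(A3)** The law of $Y$ given $X$ depends only on $v=\alpha_0^\top X$; call it $P_v$. Its variance $\sigma^2(v)$ is positive and Lipschitz on $I$, and $\sup_v\int e^{\lambda|y|}P_v(dy)<\infty$ for some $\lambda>0$. The quadratic Wasserstein distance satisfies $W_2^2(P_v,P_{v'})\le C|v-v'|$.

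Given (A2), Assumption (A3) holds for binary responses with $0<\psi_0<1$ on $I$, and for Poisson responses with $\psi_0>0$. It also holds for additive independent errors that are nondegenerate and have an exponential moment, such as Gaussian errors.

**Estimation procedures.** We treat two contrasts together.

- *Least squares:* $\ell(y,t)=-(y-t)^2/2$, with $T=\mathbb R$ and $\omega(t)=1$.
- *Maximum likelihood for $Y\in\{0,1\}$:* $\ell(y,t)=y\log t+(1-y)\log(1-t)$, with $T=(0,1)$ and $\omega(t)=1/(t(1-t))$.

In both cases $\partial_t\ell(y,t)=(y-t)\omega(t)$. The profile criterion is
$$M_n(\alpha)=\max_{\psi}\sum_{i=1}^n\Big[\ell\big(Y_i,\psi(\alpha^\top X_i)\big)-\ell\big(Y_i,\psi_0(\alpha_0^\top X_i)\big)\Big],$$
where $\psi$ ranges over the nondecreasing functions with values in the closure of $T$. The subtracted term does not depend on $\alpha$. The function $M_n$ takes finitely many values on the unit sphere, and the estimator $\hat\alpha_n$ is any of its maximizers.

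## 3. The profile criterion as a rank statistic

### 3.1. Neighbors in rank as replicates

Let $(V_i,Y_i)_{i\le n}$ be a sample with $V_i$ real, and let $N(i)$ be the successor of $i$ when the $V_i$'s are ranked. The ranking depends only on the $V_i$'s, so the ranked responses remain conditionally independent given them. Since $V_{N(i)}$ is close to $V_i$, the response $Y_{N(i)}$ can stand in for a replicate of $Y_i$. This is how $n^{-1}\sum_iY_iY_{N(i)}$ estimates $\mathbb E[\mathbb E[Y\mid V]^2]$ in [9].

The least squares criterion belongs to the same family. Up to a term free of $\alpha$, $2M_n(\alpha)$ equals $\sum_iY_i\bar Y_i$, where $\bar Y_i$ is the mean of the responses in the isotonic block of $i$ along $\alpha^\top X$. It is thus a weighted sum of products of neighbors in rank.

### 3.2. Decomposition along levels

For $t\in T$ and a half-space $A$, put
$$A_t=\{x:\psi_0(\alpha_0^\top x)>t\},\qquad S(A,t)=\sum_{i}(Y_i-t)(\mathbf 1_A-\mathbf 1_{A_t})(X_i).$$
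The empty set and $\mathbb R^d$ count as half-spaces. The next lemma is a form of the classical switch relation of isotonic regression [12].

**Lemma 3.1.** *Let $R(\alpha,t)=\max_{u\in[-\infty,\infty]}S(\{x:\alpha^\top x>u\},t)$. Then*
$$M_n(\alpha)=\int_TR(\alpha,t)\,\omega(t)\,dt .$$

*Proof.* Integrating $\partial_t\ell$ shows that the sum defining $M_n(\alpha)$ equals $\int_TS(\{\psi(\alpha^\top x)>t\},t)\,\omega(t)\,dt$. Since $\psi$ is nondecreasing, this is at most $\int_TR\,\omega$.

Conversely, let $U_t$ be the set of observations in a maximizing half-space at level $t$. These sets are totally ordered by inclusion. If $t<t'$ and $U_t\subsetneq U_{t'}$, then $\sum_{U_{t'}\setminus U_t}(Y_i-t)>\sum_{U_{t'}\setminus U_t}(Y_i-t')\ge0$, which contradicts the optimality of $U_t$. Hence $U_t$ decreases with $t$. The link $\psi(\alpha^\top X_i)=\sup\{t:i\in U_t\}$, with $\sup\emptyset=\inf T$, attains the bound. ∎

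## 4. The rate of the profile estimators

### 4.1. Main result

**Theorem 4.1.** *Assume (A1)–(A3) and consider either contrast. There is a constant $\kappa>0$ such that, with probability tending to one, every maximizer $\hat\alpha_n$ of $M_n$ satisfies*
$$\frac{n^{-4/9}}{(\log n)^{\kappa}}\le\|\hat\alpha_n-\alpha_0\|\le n^{-4/9}(\log n)^{\kappa}$$
*and*
$$\frac{n^{1/9}}{(\log n)^{\kappa}}\le M_n(\hat\alpha_n)-M_n(\alpha_0)\le n^{1/9}(\log n)^{\kappa}.$$

**Corollary 4.2.** *Under the same assumptions, $\sqrt n\,\|\hat\alpha_n-\alpha_0\|\to\infty$ in probability. A profile likelihood ratio test with a fixed critical value rejects the true index with probability tending to one.*

**Remark 4.3.** The proof is unchanged if $\alpha$ is restricted to a subset of the sphere containing a neighborhood of $\alpha_0$. It therefore covers the normalization in which one coefficient equals one. In particular, it applies to current status regression, where $Y=\mathbf 1\{\beta_0^\top X'+e\le X''\}$ and $\psi_0$ is a rescaling of the distribution function of $e$.

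The proof has three components. Write $\delta=\|\alpha-\alpha_0\|$.

1. We match the observations ranked along $\alpha$ and along $\alpha_0$, rank by rank. The overfitting terms, each of order $n^{1/3}$, then cancel in expectation up to logarithms. What remains is a drift of order $-n\delta^2$.
2. The integral of Lemma 3.1 splits into about $n^{1/3}$ nearly independent blocks. Each is perturbed by about $(n^{1/3}\delta)^{1/2}$, so the total noise is of order $n^{1/3}\delta^{1/2}$. To bound its variance from below, we freeze the pairs $(\alpha_0^\top X_i,Y_i)$ and pick the other coordinates anew.
3. The sample seen from a nearby direction can be coupled with a fresh sample seen from $\alpha_0$. Hence $\alpha_0$ is no more likely than its neighbors to be a local maximizer.

Drift and noise balance at $\delta=n^{-4/9}$, where both are of order $n^{1/9}$.

Conditioning on one of two sources of randomness, together with a limit theorem for finitely dependent variables, also appears in [9]. Localization and strong approximation are established tools for global functionals of isotonic estimators [8, 11]. Our Lemma B.5 is a perturbation argument in the spirit of [4]. The use of stationarity to spread out the location of a maximum is also known; see [20].

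### 4.2. Comparison with other procedures

For fixed $t$, $R(\cdot,t)$ is a criterion of maximum score type, and such criteria have cube root asymptotics [15]. The profile criterion averages about $n^{1/3}$ of them. This reduces their roughness without removing it.

The estimators of [3, 10] use the same isotonic fit but solve a score equation, and they are $\sqrt n$-consistent under their regularity conditions. By Theorem 4.1, the profile estimators have asymptotic relative efficiency zero with respect to them. The ratio of the errors grows only like $n^{1/18}$, which makes the phenomenon hard to detect in simulations.

## 5. Conclusion

We have shown that the least squares and maximum likelihood estimators of a monotone single index converge at rate $n^{4/9}$, up to logarithms, and hence are not $\sqrt n$-consistent. The cause is the reshuffling of neighbors in rank, which makes the criterion rough as a function of the direction. We do not identify the logarithmic factors or a limit law. Our assumptions also leave out unbounded covariates and binary links that reach $0$ or $1$ on $I$.

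## Appendix A. Proof of the localization

**Framework and notation.** An affine change of coordinates preserves half-spaces and distorts distances between directions by bounded factors. We may therefore write $X=(V,Z)$, where $\alpha_0=(1,0)$, $V$ ranges over $[0,1]$ and $\|Z\|\le1$. Directions near $\alpha_0$ correspond to indices $V_\theta=V+\theta^\top Z$, with $\|\theta\|\asymp\|\alpha-\alpha_0\|$. We write $M_n(\theta)$ for the criterion at such a direction.

Let $f$ be the density of $V$, which is bounded, and let $b(v)=\min(v,1-v)$. Fix $\rho\in(0,1)$, a point $z^\circ$ and a nondegenerate compact interval $J$ such that $\mathcal X$ contains all $(v,z)$ with $\operatorname{dist}(v,J)\le\rho$ and $\|z-z^\circ\|\le\rho$.

Put $L=(\log n)^2$ and $\Lambda=L^2$. Constants $c,C>0$ depend only on the model, and $n$ is large. We write $x\lesssim y$ for $x\le Cy$, and $x\lessapprox y$ for $x\le(\log n)^Cy$. An event holds *with high probability* (w.h.p.) if its complement has probability $O(n^{-q})$ for every $q$. All our statistics have polynomially bounded moments, so such complements are negligible when computing means and variances.

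The *Poisson sample* consists of the first $N$ terms of the i.i.d. sequence, where $N$ is an independent Poisson variable with mean $n$. Since $\mathbb P(N=n)\gtrsim n^{-1/2}$, a property that holds w.h.p. for the Poisson sample also holds w.h.p. for the sample of size $n$.

### A.1. Two preliminary lemmas

**Lemma A.1.** *Let $v,v'\in(0,1)$.*

*(i) We have $f(v)\gtrsim\min\{v/v',(1-v)/(1-v')\}^{d-1}f(v')$.*

*(ii) If $r\le\rho b(v)$ and $z\mapsto s(z)$ is measurable with $|s(z)-v|\le r$ for $\|z\|\le1$, then*
$$\int|p(s(z),z)-p(v,z)|\,dz\lesssim \frac{r}{b(v)}f(v).$$

*Proof.* The density $f(v)$ is comparable to the volume of the section $\mathcal X_v=\{z:(v,z)\in\mathcal X\}$. A homothety centered at a point of $\mathcal X$ with first coordinate $0$ or $1$ maps the section at $v'$ into the section at $v$. This gives (i).

The same homotheties, applied to a ball of radius $\rho$ in $\mathcal X$, show that $\mathcal X$ contains a ball of radius $\rho b(v)$ centered at some point $(v,z_v)$. The gauge $g$ of $\mathcal X-(v,z_v)$ is therefore $1/(\rho b(v))$-Lipschitz. If exactly one of $(s(z),z)$ and $(v,z)$ lies in $\mathcal X$, then $|g(0,z-z_v)-1|\le r/(\rho b(v))$. By homogeneity of $g$, these $z$ have volume $\lesssim r|\mathcal X_v|/b(v)$. When both points lie in $\mathcal X$, we use that $p$ is Lipschitz. This gives (ii). ∎

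Fix a compact interval $T_0\subset T$ containing $\psi_0([0,1])$ in its interior. For a set $B$, write $P(B)=\mathbb P(X\in B)$.

**Lemma A.2.** *For a sample of size $m\le2n$, w.h.p., all half-spaces $A,A'$ and all $t\in T_0$ satisfy*
$$\Big|\sum_{i}(Y_i-t)(\mathbf 1_A-\mathbf 1_{A'})(X_i)-m\,\mathbb E\big[(Y-t)(\mathbf 1_A-\mathbf 1_{A'})(X)\big]\Big|\lesssim\sqrt{mP(A\triangle A')L}+L .$$
*The same holds with $Y_i-t$ and $Y-t$ replaced by $1$. Both statements hold for the Poisson sample, with $m=n$.*

*Proof.* Discretize the parameters of the half-spaces with mesh $n^{-2}$. Every set $A\setminus A'$ then lies between two sets $B^-\subset B^+$ from a family of polynomial size, with $P(B^+\setminus B^-)\lesssim n^{-2}$. Apply Bernstein's inequality to $\mathbf 1_{B^-}$, $Y\mathbf 1_{B^-}$ and $(1+|Y|)\mathbf 1_{B^+\setminus B^-}$, and take a union bound. For the Poisson sample, condition on $N$ and use that $|N-n|\le\sqrt{nL}$ w.h.p. ∎

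Let $\mathcal L_t(A)=\mathbb E\big[|\psi_0(V)-t|\,\mathbf 1_{A\triangle A_t}(X)\big]$. Lemma A.2 gives, w.h.p.,
$$|S(A,t)+n\mathcal L_t(A)|\lesssim\sqrt{nP(A\triangle A_t)L}+L. \tag{2}$$
Since $\psi_0(V)$ has a bounded density,
$$\mathcal L_t(A)\gtrsim P(A\triangle A_t)^2. \tag{3}$$
Moreover,
$$\mathcal L_t(A)\gtrsim\|\alpha-\alpha_0\|^2\quad\text{if }t\in\psi_0(J)\text{ and }A=\{\alpha^\top x>u\}. \tag{4}$$
To see this, write $t=\psi_0(v)$ and $x_v=(v,z^\circ)$. If $\|y\|\le\rho$ and $\alpha_0^\top y>0>\alpha^\top y$, then one of the points $x_v\pm y$ belongs to $A\triangle A_t$. These $y$ have volume $\gtrsim\|\alpha-\alpha_0\|$, so (4) follows from (3).

### A.2. Reduction to a local statistic

Let $v_-$ be the largest $v\le1/2$, and $v_+$ the smallest $v\ge1/2$, such that $nf(v)b(v)^3\le\Lambda^2$. By Lemma A.1, $f$ is continuous on $(0,1)$ and $f\gtrsim b^{d-1}$. Hence equality holds at $v_\pm$, and $n^{-1/3}\lesssim b(v_\pm)\to0$. Define
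$$h(v)=\Big(\frac{\Lambda}{nf(v)}\Big)^{1/3},\qquad W(v)=[v-h(v),v+h(v)].$$
On $[v_-,v_+]$ we have
$$(\Lambda/n)^{1/3}\lesssim h(v)\le\Lambda^{-1/3}b(v). \tag{5}$$
By Lemma A.1(ii), $f$, $b$ and $h$ vary by factors $1+o(1)$ within distance $O(h(v))$ of such a $v$. When $v$ is fixed, we write $f,b,h$ for their values at $v$.

Set
$$S_\theta(u,v)=\sum_i(Y_i-\psi_0(v))\big(\mathbf 1\{V_i+\theta^\top Z_i>u\}-\mathbf 1\{V_i>v\}\big),\qquad G_\theta(v)=\max_{u\in W(v)}S_\theta(u,v),$$
and
$$D(\theta)=\int_{v_-}^{v_+}\big(G_\theta(v)-G_0(v)\big)\,w(v)\,dv,\qquad w=\omega(\psi_0)\,\psi_0'\asymp1 .$$
Note that $G_\theta(v)$ involves only the observations with $|V_i-v|\le h(v)+\|\theta\|$.

**Proposition A.3.** *There is a constant $C_0$ such that, with $\delta_*=C_0(L/n)^{1/3}$, the following hold w.h.p. for both samples. Statements (ii)–(iv) are uniform in $\|\theta\|,\|\theta'\|\le\delta_*$ and $v\in[v_-,v_+]$.*

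*(i) Every maximizer of $M_n$ corresponds to some $\theta$ with $\|\theta\|\le\delta_*$.*

*(ii) Every maximizer of $S_\theta(\cdot,v)$ on $[-\infty,\infty]$ lies within $h(v)/2$ of $v$.*

*(iii) $|M_n(\theta)-M_n(0)-D(\theta)|\lessapprox1$.*

*(iv) For $u\in W(v)$, $|S_\theta(u,v)-S_{\theta'}(u,v)|\lesssim\sqrt{n\Lambda f(v)\|\theta-\theta'\|}+L$.*

*Proof.* We first show that the levels outside $\psi_0([v_-,v_+])$ contribute $\lessapprox1$ in absolute value to $M_n(\alpha)$, for every $\alpha$. By symmetry, we treat the low levels, in three ranges.

- Let $t<\min T_0$. Then $R(\alpha,t)$ is a maximum of $\sum_{X_i\in B}(t-Y_i)$ over a family of half-spaces $B$ that includes $\emptyset$. By Lemma A.2, the mean response in any half-space with more than $CL$ observations exceeds $\min T_0$. So $0\le R(\alpha,t)\le CL(t-\min_iY_i)_+$. For least squares, $\min_iY_i\ge-L$ w.h.p. For maximum likelihood, $Y_i\ge0$ and $t\omega(t)$ is bounded near $0$. In both cases the integral is $\lessapprox1$.
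- Let $\min T_0\le t\le\psi_0(0)-v_-$. Then $\mathcal L_t(A)\ge(\psi_0(0)-t)P(A\triangle A_t)$, and (2) gives $0\le R(\alpha,t)\lesssim L/(\psi_0(0)-t)$. The integral is $\lesssim L\log n$.
- Let $\psi_0(0)-v_-\le t\le\psi_0(v_-)$. Lemma A.1(i) gives $n\mathbb P(V\le2v_-)\lesssim\Lambda^2/v_-^2$. On $\{V>2v_-\}$ we have $|\psi_0(V)-t|\gtrsim v_-$. Splitting $A\triangle A_t$ accordingly in (2) yields $R(\alpha,t)\lesssim\Lambda^2/v_-$. The choice $A=\mathbb R^d$ yields $R(\alpha,t)\gtrsim-\Lambda^2/v_-$. This range has length $\lesssim v_-$, so the integral is $O(\Lambda^2)$.

(i) By (2) and (3), $S(A,t)\le-n\mathcal L_t(A)/2+Cn^{1/3}L^{2/3}$ on $T_0$. With (4) and the preceding step,
$$M_n(\alpha)\le-cn\|\alpha-\alpha_0\|^2+Cn^{1/3}L^{2/3}.$$
Since $M_n(\alpha_0)\ge0$, (i) follows.

(ii) By (5), $\delta_*=o(h)$. Let $u\ge v+h/2$; the other side is symmetric. With $A=\{V_\theta>u\}$ and $t=\psi_0(v)$, the set $B=A\triangle A_t=\{V>v,\ V_\theta\le u\}$ contains $\{v<V\le v+h/3\}$. Hence $nP(B)\gtrsim nfh=\Lambda/h^2$, and a fixed fraction of $P(B)$ lies in $\{V\ge v+h/6\}$. So $\mathcal L_t(A)\gtrsim hP(B)$. As $L=o(\Lambda)$, (2) gives $S_\theta(u,v)\le-c\Lambda/h$. On the other hand, (2) also gives
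$$S_\theta(v,v)\ge-C\big(nf\delta_*^2+\sqrt{nf\delta_*L}+L\big)=-o(\Lambda/h).$$

(iii) This follows from Lemma 3.1, the first step, (ii) and the change of variable $t=\psi_0(v)$.

(iv) Let $r=\|\theta-\theta'\|$. The two half-spaces differ only on $\{|V_\theta-u|\le r\}$. This set has probability $\lesssim fr$ by Lemma A.1(ii), and $|\psi_0(V)-\psi_0(v)|\lesssim h$ on it. Lemma A.2 bounds the difference by $C(nfrh+\sqrt{nfrL}+L)$. Finally, $nfrh=\sqrt{nfr}\sqrt{\Lambda r/h}\lesssim\sqrt{nfr\Lambda}$. ∎

## Appendix B. Proof of the rate

**Framework and goal.** Unless stated otherwise, $D$ is computed on the Poisson sample. We state four lemmas, deduce the theorem, and then prove the lemmas.

**Lemma B.1 (mean).** *For $\|\theta\|\le\delta_*$,*
$$-Cn\|\theta\|^2-C\Lambda\log n\le\mathbb ED(\theta)\le-cn\|\theta\|^2+C\Lambda\log n.$$

**Lemma B.2 (envelope).** *W.h.p., for all $\|\theta\|\le\delta_*$,*
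$$D(\theta)\le-cn\|\theta\|^2+(\log n)^C\big(n^{1/3}\|\theta\|^{1/2}+1\big).$$

**Lemma B.3 (fresh noise).** *There is a constant $\kappa_0$ such that, for $n^{-1/2}\le\|\theta\|\le n^{-2/5}$,*
$$\sqrt{\operatorname{Var}D(\theta)}\ge n^{1/3}\|\theta\|^{1/2}(\log n)^{-\kappa_0}.$$
*Uniformly in this range, the standardized variable $D(\theta)$ tends to $\mathcal N(0,1)$ in Kolmogorov distance.*

**Lemma B.4 (replication).** *For $\|\beta\|\le n^{-4/9}$, the Poisson sample can be coupled with a copy of itself, with statistic $D'$, so that for every $\|\theta\|\le n^{-4/9}$,*
$$\operatorname{Var}\big(D(\beta+\theta)-D(\beta)-D'(\theta)\big)\lessapprox n^{1/9}.$$

### B.1. Proof of Theorem 4.1

*Upper bounds.* By Proposition A.3 and Lemma B.2, transferred to the sample of size $n$, w.h.p. every maximizer $\hat\theta$ satisfies
$$0\le M_n(\hat\theta)-M_n(0)\le-cn\|\hat\theta\|^2+(\log n)^C\big(n^{1/3}\|\hat\theta\|^{1/2}+1\big). \tag{6}$$
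Hence $\|\hat\theta\|\lessapprox n^{-4/9}$ and $M_n(\hat\theta)-M_n(0)\lessapprox n^{1/9}$.

*Lower bounds.* Put
$$\delta=n^{-4/9}(\log n)^{-\kappa_0-1},\qquad\gamma=n^{1/3}\delta^{1/2}(\log n)^{-\kappa_0-1}.$$
Then $n\delta^2=o(\gamma)$, and $\gamma$ is $n^{1/9}$ divided by a power of $\log n$. Fix an integer $K\ge1$ and a unit vector $e$, and let $\theta_i=i\delta e$ for $i\in\mathbb Z$.

Fix $0\le j\le K$ and apply Lemma B.4 with $\beta=\theta_j$. Together with Lemma B.1 and Chebyshev's inequality, it gives
$$D(\theta_{j+i})-D(\theta_j)=D'(\theta_i)+o_{\mathbb P}(\gamma),\qquad|i|\le K. \tag{7}$$
For $0<|i|\le K$, Lemma B.3 shows that $D(\theta_i)$ is asymptotically Gaussian with standard deviation at least $\gamma\log n$. Thus $\mathbb P(|D(\theta_i)|\le2\gamma)\to0$. By (7),
$$\mathbb P\big(|D(\theta_{j'})-D(\theta_j)|\le\gamma\big)\to0\qquad(0\le j<j'\le K). \tag{8}$$

Consider the events
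$$E=\Big\{\max_{|i|\le K}D(\theta_i)\le\gamma/2\Big\},\qquad E_j=\Big\{\max_{0\le i\le K}D(\theta_i)\le D(\theta_j)+\gamma\Big\}.$$
By (7), $\mathbb P(E_j)\ge\mathbb P(E)-o(1)$ for $0\le j\le K$. By (8), $\mathbb P(E_j\cap E_{j'})\to0$ for $j\ne j'$. Therefore
$$\limsup_n\mathbb P(E)\le\frac1{K+1}. \tag{9}$$

We now return to the sample of size $n$. W.h.p. the two samples differ by $m\le\sqrt{nL}$ observations, which are i.i.d. given $N$. By Lemma A.2, their contribution to $S_\theta(u,v)$, for $u\in W(v)$, is in absolute value
$$\lesssim mfh^2+\sqrt{mfhL}+L\lessapprox n^{1/12}.$$
The two versions of $D(\theta_i)$ therefore differ by $o(\gamma)$. By (9) and Proposition A.3(iii), the inequality $M_n(\hat\theta)-M_n(0)\ge\gamma/4$ holds with probability at least $1-1/(K+1)-o(1)$. Since $K$ is arbitrary and $\gamma$ does not depend on $K$, this probability tends to one. Inserting the inequality in (6) gives $\gamma\lessapprox n^{1/3}\|\hat\theta\|^{1/2}$, that is, $n^{-4/9}\lessapprox\|\hat\theta\|$. ∎

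### B.2. Proof of Lemma B.1

We use Sakhanenko's strong approximation theorem [19] (see also [21]). Let $\xi_1,\dots,\xi_m$ be independent centered variables with $\lambda\mathbb E[|\xi_k|^3e^{\lambda|\xi_k|}]\le\mathbb E\xi_k^2$ for all $k$. They can be coupled with independent centered Gaussian variables $\xi_k'$ of the same variances so that, for an absolute constant $c>0$,
$$\mathbb E\exp\Big(c\lambda\max_{j\le m}\Big|\sum_{k\le j}(\xi_k-\xi_k')\Big|\Big)\le1+\lambda\Big(\sum_k\mathbb E\xi_k^2\Big)^{1/2}. \tag{10}$$

Fix $v\in[v_-,v_+]$, and let $t=\psi_0(v)$ and $\delta=\|\theta\|$. Let $f_\theta$ be the density of $V_\theta$. Let $\psi_\theta$ and $\sigma_\theta^2$ be the conditional mean and variance of $Y$ given $V_\theta$. Put $a=\theta^\top\mathbb E[Z\mid V=v]$, so that $|a|\le\delta$.

For $|u-v|\le2h$, Lemma A.1(ii), applied at $u$ and at $v$, gives
$$f_\theta(u+a)=f(u)\big(1+O(\delta/b)\big),\qquad\mathbb E[Z\mid V_\theta=u+a]=\mathbb E[Z\mid V=v]+O(h/b).$$
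On $\{V_\theta=u+a\}$ we have $V=u+a-\theta^\top Z$. A Taylor expansion thus yields
$$\psi_\theta(u+a)=\psi_0(u)+O(\delta h/b),\qquad\sigma^2_\theta(u+a)=\sigma^2(u)+O(\delta).$$

Define the increasing map $\phi$ on $W(v)$ by $\int_{v+a}^{\phi(u)}f_\theta(s)\,ds=\int_v^uf(s)\,ds$. Then $\phi(u)=u+a+O(\delta h/b)$, and so
$$\psi_\theta(\phi(u))=\psi_0(u)+O(\delta h/b),\qquad\sigma_\theta(\phi(u))=\sigma(u)+O(\delta). \tag{11}$$
The map $\phi$ sends a Poisson process of intensity $nf$ on $W(v)$ to one of intensity $nf_\theta$ on $\phi(W(v))$. It preserves ranks, counted from $v$ and from $v+a$ respectively.

By Proposition A.3(ii), w.h.p. $G_\theta(v)=S_\theta(v+a,v)+H_\theta$, where
$$H_\theta=\max_{u\in\phi(W(v))}\big(S_\theta(u,v)-S_\theta(v+a,v)\big).$$
Rank the observations by $V_\theta$. Then $H_\theta$ is the largest of the partial sums of $Y_i-t$ going left from $v+a$, and of $t-Y_i$ going right, the empty sum included. The variable $G_0(v)$ has the same form, with ranks taken along $V$ from $v$.

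To compare the expectations, match the two sets of locations by $\phi$ and condition on them. In each ranked sequence the responses are independent. By (A3), they satisfy the hypothesis of (10) after centering, with a fixed $\lambda$. Replacing them by Gaussian variables changes each expected maximum by $O(\log n)$.

Now build the two Gaussian sequences from the same standard variables. The mean number of locations is $\lesssim nfh=\Lambda/h^2$. By (11) and Doob's inequality,
$$|\mathbb EH_\theta-\mathbb EG_0(v)|\lesssim\log n+\frac{\Lambda}{h^2}\cdot\frac{\delta h}{b}+\frac{\sqrt\Lambda}{h}\,\delta\lesssim\frac{\Lambda}{b}.$$
The integral of this bound over $[v_-,v_+]$ is $O(\Lambda\log n)$.

Finally, $\mathbb ES_\theta(v+a,v)=-n\mathcal L_t(\{V_\theta>v+a\})$. This loss is nonnegative. It is $O(\delta^2)$, because the two half-spaces differ only where $|V-v|\le2\delta$. For $v\in J$ it is at least $c\delta^2$, by (4). Integrating in $v$ proves the lemma. ∎

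### B.3. Proof of Lemma B.2

Let $v_1=v_-$, $h_k=h(v_k)$ and $v_{k+1}=v_k+h_k$, stopping when $v_+$ is reached. By (5), there are $O(n^{1/3})$ blocks $[v_k,v_{k+1})$, and $\sum_kh_k\lesssim1$. Let $D_k(\theta)$ be the contribution of the $k$-th block to $D(\theta)$.

The variable $D_k(\theta)$ depends only on the observations whose $V_i$ lies within $1.1h_k$ of the block. A Poisson process is independent on disjoint sets, and consecutive $h_k$ have ratio $1+o(1)$. Hence the sequence $(D_k(\theta))_k$ is $4$-dependent.

Let $\delta=\|\theta\|$. By Proposition A.3(iv) and the identity $nfh^3=\Lambda$, w.h.p.
$$|D_k(\theta)|\le B_k:=C\big(\Lambda\sqrt{\delta/h_k}+Lh_k\big),\qquad\text{where}\quad B_k\lessapprox n^{1/6}\delta^{1/2}+h_k. \tag{12}$$
In particular, $\sum_kB_k^2\lessapprox n^{2/3}\delta+1$. Clip $D_k(\theta)$ at $\pm B_k$ and apply Hoeffding's inequality to each residue class of $k$ modulo $5$. We get, w.h.p.,
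$$|D(\theta)-\mathbb ED(\theta)|\lessapprox n^{1/3}\delta^{1/2}+1.$$
A union bound extends this to a grid of mesh $1/n$. By Proposition A.3(iv), rounding the coordinates of $\theta$ toward zero on this grid changes $D(\theta)$ by $\lessapprox1$. Lemma B.1 completes the proof. ∎

### B.4. Proof of Lemma B.3

The error $\varepsilon=Y-\psi_0(V)$ is conditionally centered, with variance bounded below and fourth moment bounded above. Hence there is $\eta>0$ such that $\mathbb P(\varepsilon\ge\eta\mid V)\ge\eta$ and $\mathbb P(\varepsilon\le-\eta\mid V)\ge\eta$. Call an observation *high* if $\varepsilon_i\ge\eta$ and *low* if $\varepsilon_i\le-\eta$.

Let $\hat u_\theta(v)$ be the smallest maximizer of $S_\theta(\cdot,v)$ on $W(v)$. We first show that the maximum for $\theta=0$ is well separated.

**Lemma B.5.** *Let $v\in J$ and $\hat u=\hat u_0(v)$. With probability $1-o(1)$, uniformly in $v$, every $u\in W(v)$ with $|u-\hat u|\ge2n^{-1/2}$ satisfies*
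$$S_0(u,v)\le S_0(\hat u,v)-\frac{\sqrt{n|u-\hat u|}}{2L^2}.$$

*Proof.* Write $S=S_0(\cdot,v)$. Fix $x\in[n^{-1/2},h]$, and put $y=\sqrt{nx}/L^2$ and $Q_j=[jx,(j+1)x)$. For each $Q_j$ that meets $W(v)$, define
$$\Gamma_j^+=\max_{Q_j}S-\max_{u\ge(j+2)x}S,\qquad\Gamma_j^-=\max_{Q_j}S-\max_{u<(j-1)x}S.$$
All maxima are restricted to $W(v)$, and $\max\emptyset=-\infty$. Consider the events
$$F_j=\{\Gamma_j^-\ge0,\ 0\le\Gamma_j^+<y\},\qquad F_j'=\{\Gamma_j^-\ge0,\ \Gamma_j^+>0\}.$$
If some $u\ge\hat u+2x$ in $W(v)$ has $S(u)>S(\hat u)-y$, then some $F_j$ occurs. Also, $F_j'$ and $F'_{j'}$ are incompatible when $j'\ge j+2$, so $\sum_j\mathbb P(F_j')\le2$.

Let $\nu$ be the number of high observations with $V_i\in Q_{j+1}$. It is Poisson with mean $\mu\asymp nx$. Delete these observations one at a time, in uniformly random order. Each deletion leaves $\Gamma_j^-$ unchanged and lowers $\Gamma_j^+$ by $Y_i-\psi_0(v)\ge\eta/2$.

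Given $\nu=m+r$, the sample after $r$ deletions has the law of the original sample given $\nu=m$. If $m\le\mu+\sqrt{\mu L}$ and $1\le r\le\sqrt{\mu/L}$, then
$$\frac{\mathbb P(\nu=m)}{\mathbb P(\nu=m+r)}=\frac{(m+1)\cdots(m+r)}{\mu^r}\le\big(1+2\sqrt{L/\mu}\big)^r\le e^2.$$
Consequently, for each such $r$,
$$\mathbb P\big(F_j,\ \nu\le\mu+\sqrt{\mu L}\big)\le e^2\,\mathbb P\big(\nu\ge r,\ F_j\text{ holds after }r\text{ deletions}\big).$$
Along the sequence of deletions, $F_j$ holds for at most $1+2y/\eta$ values of $r$. If it holds for some $r\ge1$, the original sample satisfies $F_j'$. Summing over $r$, we obtain
$$\mathbb P(F_j)\lesssim\frac{1+y}{\sqrt{\mu/L}}\,\mathbb P(F_j')+e^{-cL}.$$
Hence $\sum_j\mathbb P(F_j)\lesssim L^{-3/2}$.

Points $u\le\hat u-2x$ are handled in the same way, by deleting the low observations in $Q_{j-1}$. A union bound over the $O(\log n)$ scales $x=2^in^{-1/2}\le h$ gives a total probability $o(1)$. For a given $u$, use the scale with $2x\le|u-\hat u|<4x$. ∎

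Write $\theta=\delta e$ with $\|e\|=1$, and put $\tau=n^{-1/3}L^{-3}$ and $x_0=\delta L^7$.

*Step 1: the maximizers move little.* Let $v\in J$, $\hat u=\hat u_0(v)$ and $|v'-v|\le\tau$. By Proposition A.3(ii), w.h.p. both $\hat u$ and $u=\hat u_\theta(v')$ lie in $W(v)\cap W(v')$. Suppose that $|u-\hat u|\ge x_0$. Then $O(n|u-\hat u|)$ values $V_i$ lie between the two points, by Lemma A.2. With Proposition A.3(iv),
$$0\le S_\theta(u,v')-S_\theta(\hat u,v')\le S_0(u,v)-S_0(\hat u,v)+C\tau n|u-\hat u|+C\sqrt{n\Lambda\delta}.$$
Since $x_0\le|u-\hat u|\lesssim(\Lambda/n)^{1/3}$, the last two terms are $o(\sqrt{n|u-\hat u|}/L^2)$. This is impossible on the event of Lemma B.5. Thus, with probability $1-o(1)$, uniformly in $v\in J$,
$$|\hat u_\theta(v')-\hat u_0(v)|<x_0\quad\text{for all }|v'-v|\le\tau. \tag{13}$$

*Step 2: a Pick-Freeze computation.* Let $\mathcal F$ be generated by the pairs $(V_i,Y_i)$, ranked by $V_i$. By (A3), given $\mathcal F$ the $Z_i$ are independent, and $Z_i$ has the law of $Z$ given $V=V_i$. Put $\zeta_i=e^\top Z_i$.

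Let $(g_k)$ be a maximal grid of $J$ with spacing $2\tau$. Let $\mathcal H$ be the set of high observations with $|V_i-\hat u_0(g_k)|\le2x_0$ for some $k$. It is $\mathcal F$-measurable. Define
$$\Xi=\sum_{i\in\mathcal H}\big(\zeta_i-\mathbb E[\zeta_i\mid\mathcal F]\big).$$
Then $\mathbb E\Xi=0$ and, by Lemma A.2,
$$\mathbb E\Xi^2\le\mathbb E|\mathcal H|\lesssim nx_0/\tau\lessapprox n^{4/3}\delta. \tag{14}$$

Let $Z_i'$ be conditionally independent copies of the $Z_i$, and let $\zeta_i'=e^\top Z_i'$. Write $D=D(\theta)$, and let $D^{(i)}$ be its value when $Z_i$ alone is replaced by $Z_i'$. Then
$$\mathbb E[D\,\Xi]=\frac12\,\mathbb E\sum_{i\in\mathcal H}(D^{(i)}-D)(\zeta_i'-\zeta_i). \tag{15}$$

The variable $G_0$ does not depend on $Z_i$. The variable $G_\theta(v')$ depends on it only if $|V_i-v'|\le h(v')+\delta$. In that case $Y_i-\psi_0(v')\ge\eta/2$ for a high observation, so $G_\theta(v')$ is nondecreasing in $\zeta_i$. Every term in (15) is therefore nonnegative. Moreover, evaluating the new sum at the old maximizer shows that the replacement increases $G_\theta(v')$ by at least $\eta/2$ whenever
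$$V_i+\delta\zeta_i\le\hat u_\theta(v')<V_i+\delta\zeta_i'. \tag{16}$$

Let $\zeta^\circ=e^\top z^\circ$. Say that a high observation is *movable at $u$* if
$$\zeta_i\le\zeta^\circ-\rho/2\qquad\text{and}\qquad u-\delta\rho/2<V_i+\delta\zeta_i\le u.$$
Apply Chernoff's bound on a grid of intervals of length $\delta\rho/4$. It shows that, w.h.p., at least $cn\delta$ observations are movable at $u$, simultaneously for all $u$ within $\rho/2$ of $J$.

Let $|v'-g_k|\le\tau$, and suppose that (13) holds for $v=g_k$. Every observation movable at $\hat u_\theta(v')$ then belongs to $\mathcal H$. Given the whole sample, the event $\zeta_i'\ge\zeta^\circ$ has probability at least $c$. On this event, (16) holds and $\zeta_i'-\zeta_i\ge\rho/2$. Integrating over $v'\in[g_k-\tau,g_k+\tau]$ and summing over $k$, we obtain
$$\mathbb E[D\,\Xi]\gtrsim n\delta.$$
By the Cauchy–Schwarz inequality and (14),
$$\operatorname{Var}D\ge\frac{(\mathbb E[D\,\Xi])^2}{\mathbb E\Xi^2}\ge n^{2/3}\delta\,(\log n)^{-C}.$$

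*Step 3: asymptotic normality.* We use the Berry–Esseen bound for $m$-dependent variables [6, Theorem 2.6]. If a sum of centered $m$-dependent variables $\xi_k$ has variance $s^2$, its standardized law is within $C_m\sum_k\mathbb E|\xi_k|^3/s^3$ of $\mathcal N(0,1)$ in Kolmogorov distance.

Apply this to the clipped and centered $D_k(\theta)$. By (12), $\sum_kB_k^3\lessapprox n^{5/6}\delta^{3/2}+1$. By Step 2, $n\delta^{3/2}\lessapprox s^3$. Since $\delta\ge n^{-1/2}$, the ratio tends to zero. ∎

### B.5. Proof of Lemma B.4

Let $\delta=n^{-4/9}$, and consider the sheared sample $(V_i+\beta^\top Z_i,Z_i,Y_i)$. On this sample, $S_\theta(u,v)$ takes the value $S_{\beta+\theta}(u,v)-S_\beta(v,v)$ of the original one. Hence $D(\beta+\theta)-D(\beta)$ is exactly the statistic $D(\theta)$ of the sheared sample.

The sheared sample is Poisson with intensity
$$n\,p(s-\beta^\top z,z)\,P_{s-\beta^\top z}(dy)\,ds\,dz.$$
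We couple it with a Poisson sample of intensity $n\,p(s,z)P_s(dy)\,ds\,dz$ as follows. The two samples share locations $(s,z)$ with intensity $n\min\{p(s-\beta^\top z,z),p(s,z)\}$. At these locations, the two responses $Y,Y'$ are coupled through their quantile functions. By (A2) and (A3),
$$\mathbb E[Y-Y'\mid s,z]=O(\delta),\qquad\mathbb E[(Y-Y')^2\mid s,z]=O(\delta).$$
Every other location belongs to one sample only. The coupled object is again a Poisson process.

Fix $v\in[v_-,v_+]$ and consider the slab $|s-v|\le2h$. It contains on average $O(nfh)$ shared locations. By Lemma A.1(ii), it contains on average $O(nfh\delta/b)$ unshared ones. For $u\in W(v)$, the two versions of $S_\theta(u,v)$ differ by
$$\sum_{i\text{ in the slab}}\xi_i\big(\mathbf 1\{s_i+\theta^\top z_i>u\}-\mathbf 1\{s_i>v\}\big).$$
Here $\xi_i=Y_i-Y_i'$ at a shared location. At an unshared location, $\xi_i=\pm(Y_i-\psi_0(v))$, which has conditional mean $O(h)$ and bounded conditional second moment.

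As $h\le b$, the mean of this sum is $O(nfh\delta)$, uniformly in $u$. The centered sum $\sum_i\xi_i\mathbf 1\{s_i+\theta^\top z_i>u\}$ has independent increments in $u$, with total variance $O(nfh\delta/b)$. The same variance bound holds for $\sum_i\xi_i\mathbf 1\{s_i>v\}$. By Doob's inequality and $nfh=\Lambda/h^2$, the two versions of $G_\theta(v)$ differ by a variable with second moment
$$\lesssim\frac{\Lambda\delta}{h^2b}+\frac{\Lambda^2\delta^2}{h^4}.$$
This applies to $G_0(v)$ as well.

The contributions of the blocks of Section B.3 to $D(\beta+\theta)-D(\beta)-D'(\theta)$ are $4$-dependent. Their sum therefore has variance
$$\lesssim\sum_k\Big(\frac{\Lambda\delta}{b(v_k)}+\frac{\Lambda^2\delta^2}{h_k^2}\Big)\lessapprox n^{1/3}\delta+n\delta^2\lesssim n^{1/9}.$$
We used (5), the bound $O(n^{1/3})$ on the number of blocks, and $\sum_kh_k/b(v_k)\lesssim\log n$. ∎
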